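\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\FF{\mathbb F}
\newcommand\Symm{\mathfrak S}
\newcommand\ii{\mathrm i}
\newcommand\eps{\varepsilon}
\newcommand\dn{^{\downarrow}}

\begin{document}

\title{Convex Equipartitions beyond Prime Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The generalized Nandakumar--Ramana Rao conjecture asks for a partition of a convex body in $\R^d$
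into $n$ convex pieces of equal measure on which $d-1$ given continuous functions are equalized.
We show that it holds if and only if $d\le2$ or $n$ is a prime power. In all other cases every convex body
carries a counterexample, and for large $d$ a fixed fraction of the functions can be omitted from it.
On the other hand, two functions can always be equalized if $n$ is twice a prime and $d\ge5$.
\end{abstract}

\section{Introduction}

Can every convex polygon be cut into $n$ convex pieces that agree in area and in perimeter?
This question of Nandakumar \& Ramana Rao \cite{NRR} has a natural extension to higher dimensions.
Throughout, $K\subset\R^d$ is a convex body and $\mu$ is an absolutely continuous probability measure on~$K$.
An \emph{equipartition} is an $n$-tuple of convex bodies $C_1,\dots,C_n$ with disjoint interiors and union $K$
such that $\mu(C_k)=\frac1n$ for all~$k$. It \emph{equalizes} a function $f$ if $f(C_1)=\dots=f(C_n)$.
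Continuity of functions of convex bodies refers to the Hausdorff metric.

\begin{conjecture}[Generalized Nandakumar--Ramana Rao conjecture; see {\cite[Conj.~1.2]{BS}}]\label{conj}
For all $K\subset\R^d$, $\mu$ and $n\ge2$, any $d-1$ continuous real functions on the space of convex bodies
are simultaneously equalized by some equipartition into $n$ pieces.
\end{conjecture}

The planar case $n=3$ is due to B\'ar\'any, Blagojevi\'c \& Sz\H{u}cs \cite{BBS}.
Karasev, Hubard \& Aronov \cite{KHA} and Blagojevi\'c \& Ziegler \cite{BZ} proved the conjecture for all $d$ when $n$ is a prime power.
Their proofs pass through the configuration space $F(\R^d,n)$ of $n$ distinct labeled points and the
$\Symm_n$-representation $W_n=\{x\in\R^n:x_1+\dots+x_n=0\}$. The main theorem of \cite{BZ} says that an equivariant map
\begin{equation}\label{eq:map}
F(\R^d,n)\ \longrightarrow_{\Symm_n}\ S(W_n^{\oplus(d-1)})
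\end{equation}
exists precisely when $n$ is not a prime power.

The existence of \eqref{eq:map} does not disprove Conjecture~\ref{conj}. It produces ``functions'' whose value on a piece depends on
the entire partition, whereas in the conjecture the value depends on that piece alone.
The difference matters: Akopyan, Avvakumov \& Karasev \cite{AAK} proved the conjecture for $d=2$ and all~$n$.
More generally, they showed that $d-1$ measures and \emph{one} continuous function can be equalized in $\R^d$ for all $n$,
extending the result for $d$ measures by Sober\'on \cite{Sob} and Karasev et al.\ \cite{KHA}.
They left open the case of two functions, already in~$\R^3$.
Blagojevi\'c \& Sadovek \cite{BS} showed that test maps on spaces of iterated partitions do not reach beyond prime powers either.

Here we settle all the remaining cases of the conjecture.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and let $n\ge2$ not be a prime power. For every $K\subset\R^d$ and every $\mu$ there are two continuous
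real functions $f_1,f_2$ and $d-3$ absolutely continuous probability measures $\mu_3,\dots,\mu_{d-1}$ on $K$
such that no equipartition into $n$ pieces equalizes all of
\[
f_1,\ f_2,\ \mu_3,\dots,\mu_{d-1}.
\]
\end{theorem}

For example, there are two continuous functions that are not equalized by any partition of the $3$-cube into six convex pieces of equal volume.
Since measures are continuous functions of convex bodies, Theorem~\ref{thm:main} and the results quoted above give a complete classification.

\begin{corollary}\label{cor:iff}
Let $n\ge2$ and $d=a+b$ with $a\ge1$, $b\ge0$. The statement
\begin{quote}
``any $a$ absolutely continuous probability measures on a convex body in $\R^d$ and any $b$ continuous functions
are equalized by some partition into $n$ convex bodies''
\end{quote}
is true if and only if $b\le1$ or $n$ is a prime power.
In particular, Conjecture~\ref{conj} holds for the pair $(d,n)$ if and only if $d\le2$ or $n$ is a prime power.
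\end{corollary}

In high dimensions the conjecture fails by a margin that is linear in~$d$.

\begin{theorem}\label{thm:linear}
Let $n\ge2$ not be a prime power and let $d\ge2n$. For every $K\subset\R^d$ and every $\mu$ there are
\[
d+2-\Big\lfloor\frac{d-1}{2n-1}\Big\rfloor
\]
continuous real functions that are not simultaneously equalized by any equipartition into $n$ pieces.
\end{theorem}

One might expect that two functions suffice for a counterexample in every dimension. Indeed,
Avvakumov, Karasev \& Skopenkov \cite[Thm.~2.2]{AKS} proved that if $n$ is not a prime power, then every finite free
$\Symm_n$-complex maps equivariantly to $S(W_n^{\oplus2})$. Our third result shows that this expectation is wrong,
so the measures in Theorem~\ref{thm:main} cannot simply be dropped.

\begin{theorem}\label{thm:two}
Let $n=2q$, where $q$ is a power of an odd prime~$p$. Assume that $q=p$ and $d\ge5$, or that $d\ge2n-3$.
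Then for any two continuous real functions, every convex body in $\R^d$ has a partition into $n$ convex pieces of equal volume
that equalizes both.
\end{theorem}

Thus for $d\ge5$ every convex body in $\R^d$ can be cut into six convex pieces of equal volume, surface area and mean width.

The proof of Theorem~\ref{thm:main} has two parts. In Section~\ref{sec:reduction} we use measures on thin tubes to force the pieces
to be stacked on top of each other. Each piece then determines its own position in the stack, and we are left with a problem about $n$ complex
numbers of sum zero. In Section~\ref{sec:surface} we solve this problem on a connected Riemann surface, where the only obstruction is the winding number
\[
1+x_1\binom n1+x_2\binom n2+\dots+x_{n-1}\binom n{n-1},
\]
with integers $x_j$ that we are free to choose. By Ram's theorem \cite{Ram}, these binomial coefficients have greatest common divisor $1$
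if $n$ is not a prime power, so the obstruction can be made zero. The same arithmetic governs the obstruction cocycle of \cite{BZ} and the
equivariant self-maps of spheres of degree zero in \cite{AK,AKS}. What is new here is a map of degree zero that acts on each coordinate separately,
together with a way to cancel its zeros that respects this form. The cancellation plays the role that the Whitney trick of
Mabillard \& Wagner \cite{MW} has in the topological Tverberg problem, and our use of auxiliary functions is in the spirit of the constraint method \cite{BFZ}.
Theorems~\ref{thm:linear} and~\ref{thm:two} are proved in Sections~\ref{sec:linear} and~\ref{sec:two}.

\section{From Convex Partitions to Zero-Sum Vectors}\label{sec:reduction}

In this section we derive Theorem~\ref{thm:main} from the following statement, which is proved in Section~\ref{sec:surface}.

\begin{proposition}\label{prop:key}
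Let $n\ge2$ not be a prime power. There are a continuous map $g:\C\to\C$ with $g(rz)=r^2g(z)$ for all $r\ge0$,
and a bounded continuous map $\psi:\C^2\to\C$, such that for all $z_1,\dots,z_n\in\C$ with $z_1+\dots+z_n=0$ the following hold.
\begin{itemize}
\item[\rm(a)] If $g(z_1)=\dots=g(z_n)$, then $z_1=\dots=z_n=0$.
\item[\rm(b)] The $n$ numbers
\[
g(z_1)+1,\quad g(z_2)+\psi(z_1,z_2),\quad g(z_3)+3,\quad\dots,\quad g(z_n)+n
\]
are not all equal.
\end{itemize}
\end{proposition}

To use part (b) we need each piece to determine its index~$k$, and the second piece to determine $z_1$ as well as~$z_2$.

By moving a supporting hyperplane of $K$ slightly inwards, we find a hyperplane $H$ that meets the interior of $K$ and bounds a halfspace
of $\mu$-measure less than~$\frac1n$. Choose affine coordinates $(y,h)\in\R^{d-1}\times\R$ with $H=H'\times\R$,
and points $b_1,\dots,b_{d-1}$ that affinely span $H'$, such that all segments $\{b_j\}\times[0,1]$ lie in the interior of~$K$.
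We call $h$ the \emph{height}. Let $B_j\subset\R^{d-1}$ be the closed ball of a small radius $\rho$ around~$b_j$, and let $\mu_j$ be
the normalized Lebesgue measure on the \emph{tube}
\[
T_j:=B_j\times[0,1]\ \subset\ K,\qquad 1\le j\le d-1.
\]
For a compact convex set $C$ let
\[
C\dn:=\{(y,h-s):(y,h)\in C,\ s\ge0\}.
\]
Both $\mu_j(C)$ and $\mu_j(C\dn)$ are continuous in~$C$: along a convergent sequence the indicator functions converge
outside the boundary of the limit set, which is a null set.

\begin{lemma}\label{lem:stack}
If $\rho$ is small enough, then the pieces of any equipartition with $\mu_j(C_k)\ge\frac1{2n}$ for all $j$ and $k$
can be numbered in such a way that
\[
\mu_j(C_k\dn)=\mu_j(C_1)+\dots+\mu_j(C_k)\qquad\text{for all $j$ and $k$.}
\]
\end{lemma}

\begin{proof}
We claim that there are $\rho_0,M>0$ such that for $\rho\le\rho_0$, every hyperplane that meets all the tubes and has $\mu$-measure at least
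$\frac1n$ on both sides is the graph $h=a(y)$ of an affine function with $\|\nabla a\|\le M$. Otherwise a sequence of such hyperplanes, with $\rho\to0$,
converges to a vertical hyperplane that meets all the segments $\{b_j\}\times[0,1]$. This limit is~$H$, and it has measure at least $\frac1n$ on both sides,
a contradiction. Fix $\rho\le\rho_0$ with $2\rho M<\frac1{4n}$. Then any such function $a$ varies by less than $\frac1{4n}$ on each ball~$B_j$.

Now consider an equipartition as in the lemma, and choose a separating hyperplane for each pair of pieces. Each tube is connected and meets both pieces,
so the claim applies to these hyperplanes. The heights of the points of $C_k\cap T_j$ form an interval of length at least $\frac1{2n}$; let $h_{kj}$ be its midpoint.
If $C_k$ lies below the graph of $a$, then $a\ge h_{kj}+\frac1{4n}$ at some point of $B_j$, and hence $a>h_{kj}$ on all of~$B_j$.
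Likewise, if $C_k$ lies above the graph, then $a<h_{kj}$ on~$B_j$. Thus the disk $B_j\times\{h_{kj}\}$ is strictly on the side of $C_k$
for each of the $n-1$ hyperplanes that separate $C_k$ from another piece. So it meets no other piece, and it is contained in~$C_k$.

Number the pieces so that $h_{11}<\dots<h_{n1}$. Then for $l<k$ the piece $C_l$ lies below, and $C_k$ above, the hyperplane that separates them.
Hence $C_l\cap T_j$ lies below the disk $B_j\times\{h_{kj}\}$, and thus in $C_k\dn$.
For $l>k$ the separating hyperplane has $C_k\dn$ below it and $C_l$ above it, so $C_l\cap C_k\dn$ is a null set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\rho$ as in Lemma~\ref{lem:stack}, and $g,\psi$ as in Proposition~\ref{prop:key}. Let $N:=\max\{n,\sup|\psi|\}$.
By part (a), homogeneity and the compactness of the unit sphere, there is an $R>0$ such that
\begin{equation}\label{eq:proper}
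\sum_k z_k=0\ \text{ and }\ \max_{k,l}|g(z_k)-g(z_l)|\le2N\qquad\Longrightarrow\qquad\max_k|z_k|\le R.
\end{equation}
With $\ii=\sqrt{-1}$ we put
\begin{align*}
z(C)&:=4n^2R\,\big((\mu_1(C)-\tfrac1n)+\ii\,(\mu_2(C)-\tfrac1n)\big),\\
z'(C)&:=4n^2R\,\big((\mu_1(C\dn)-\tfrac2n)+\ii\,(\mu_2(C\dn)-\tfrac2n)\big)-z(C).
\end{align*}
Choose a continuous function $\chi:\R\to[0,1]$ that equals $1$ on $[-\frac14,\frac14]$ and vanishes outside $(-\frac12,\frac12)$,
and let $\chi_k(C):=\chi(n\mu_1(C\dn)-k)$ for $1\le k\le n$. Our two functions are the real and imaginary parts of
\begin{equation}\label{eq:f}
f(C)\ :=\ g(z(C))\ +\ \chi_2(C)\,\psi\big(z'(C),z(C)\big)\ +\ \sum_{k\ne2}k\,\chi_k(C).
\end{equation}
At most one $\chi_k(C)$ is nonzero, so $|f(C)-g(z(C))|\le N$.

Suppose that an equipartition equalizes $f$ and $\mu_3,\dots,\mu_{d-1}$. The numbers $z_k:=z(C_k)$ have sum zero, so \eqref{eq:proper} yields $|z_k|\le R$.
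Consequently $|\mu_j(C_k)-\frac1n|\le\frac1{4n^2}$ for all $j$ and~$k$, and we may number the pieces as in Lemma~\ref{lem:stack}.
Then $|n\mu_1(C_k\dn)-k|\le\frac14$, so $\chi_k(C_k)=1$, and moreover $z'(C_2)=z_1$.
Thus $f(C_1),\dots,f(C_n)$ are the $n$ numbers of Proposition~\ref{prop:key}(b), which are not all equal.
\end{proof}

\begin{remark}
The map \eqref{eq:f} is a continuous function of the four numbers $\mu_1(C)$, $\mu_2(C)$, $\mu_1(C\dn)$, $\mu_2(C\dn)$.
By the Blaschke selection theorem the space of equipartitions is compact, so any sufficiently close uniform approximation of $f$ is a counterexample as well.
Hence $f_1$ and $f_2$ may be chosen to be polynomials in these four numbers.
\end{remark}

\section{A Riemann Surface Model for the Coincidences}\label{sec:surface}

We now prove Proposition~\ref{prop:key}. As $n$ is not a prime power, we have $n\ge6$, and by Ram's theorem \cite{Ram}
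(see \cite[Sect.~4]{BZ} for a proof) there are integers $x_1,\dots,x_{n-1}$ with
\begin{equation}\label{eq:ram}
1+\sum_{j=1}^{n-1}x_j\binom nj=0.
\end{equation}

\subsection{A branched double cover of the plane}

Let $c_j:=\frac{2j}n-1$ for $0\le j\le n$. We encode the integers $x_j$ in the winding numbers of a curve around these points.

\begin{lemma}\label{lem:curve}
There is a smooth closed curve $w:\R/2\pi\Z\to\C\setminus\{c_0,\dots,c_n\}$ such that
\begin{itemize}
\item[\rm(i)] $w(\theta+\pi)=-w(\theta)$;
\item[\rm(ii)] the winding numbers $m_j$ of $w$ around the points $c_j$ satisfy $m_j=m_{n-j}$ and
\[
\sum_{j=0}^n\binom nj(1+m_j)=0;
\]
\item[\rm(iii)] for each $\lambda\in[0,1]$, the map $\zeta_\lambda(re^{\ii\theta}):=re^{\ii\theta}(1+\lambda w(\theta))$ is a homeomorphism of~$\C$.
\end{itemize}
\end{lemma}

\begin{proof}
We work in the domain $\Omega:=\{z:|\mathrm{Re}\,z|<1\}\setminus\{c_1,\dots,c_{n-1}\}$, which satisfies $\Omega=-\Omega$.
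Start with the circle $r_0e^{-\ii\theta}$, where $1-\frac2n<r_0<1$. It has winding number $-1$ around each of $c_1,\dots,c_{n-1}$.
Insert into its first half a loop in $\Omega$ that winds $x_j$ times around $c_j$ for all $0<j<n$, and insert the image of this loop under $z\mapsto-z$
into the second half. This image winds $x_j$ times around $-c_j=c_{n-j}$. Smoothing by convolution gives a curve in $\Omega$ with property (i) and with
\[
m_0=m_n=0,\qquad m_j=x_j+x_{n-j}-1\quad\text{for }0<j<n.
\]
The sum in (ii) is therefore twice the left-hand side of \eqref{eq:ram}.

Now multiply the imaginary part of $w$ by a small $\delta>0$. This preserves (i) and (ii). The curve $1+\lambda w$ lies in the right half-plane,
and its real part has a positive lower bound that is independent of $\delta$ and~$\lambda$. Hence
\[
\frac{d}{d\theta}\arg(1+\lambda w)=\mathrm{Im}\,\frac{\lambda w'}{1+\lambda w}=O(\delta)
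\]
uniformly in $\theta$ and~$\lambda$. For small $\delta$ the function $\theta+\arg(1+\lambda w(\theta))$ is strictly increasing, and it grows by $2\pi$
over one period. So $\zeta_\lambda$ permutes the rays from the origin by a homeomorphism of the circle and rescales each of them by a positive factor. This gives (iii).
\end{proof}

\begin{example}
For $n=6$ we have $1-\binom61-\binom62+\binom63=0$, so we may take $(x_1,\dots,x_5)=(-1,-1,1,0,0)$.
The curve $w$ then winds once counterclockwise around $0$, and twice clockwise around each of $\pm\frac13$ and $\pm\frac23$.
\end{example}

Write $\zeta:=\zeta_1$ and define
\[
g(z):=\big(\zeta^{-1}(z)\big)^2.
\]
Since $\zeta(rs)=r\zeta(s)$ for $r\ge0$, we have $g(rz)=r^2g(z)$. The solutions of $g(z)=s^2$ are $z=\zeta(\pm s)$.
By (i), the function $E(s):=\zeta(s)-s$ is even. So if $s=re^{\ii\theta}$ and exactly $j$ of the signs $\eps_1,\dots,\eps_n\in\{\pm1\}$ are negative, then
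\begin{equation}\label{eq:sum}
\sum_{k=1}^n\zeta(\eps_ks)\ =\ (n-2j)s+nE(s)\ =\ ns\,\big(w(\theta)-c_j\big).
\end{equation}
The right-hand side vanishes only for $s=0$. This proves Proposition~\ref{prop:key}(a).

\subsection{Computing the obstruction}

Let $I:=\{1,\dots,n\}\setminus\{2\}$. We parametrize the solutions of the equations $g(z_k)+k=t$, $k\in I$, by the affine algebraic curve
\[
\Sigma:=\big\{(t,(s_k)_{k\in I})\in\C\times\C^I\ :\ s_k^2=t-k\ \text{ for all }k\in I\big\},
\]
via $z_k=\zeta(s_k)$. At any point at most one of the $s_k$ vanishes, so $\Sigma$ is smooth.
The coordinate $t$ presents $\Sigma$ as a branched cover of $\C$ with $2^{n-1}$ sheets. A small loop around $t=k$ changes the sign of $s_k$
and of no other coordinate, so the monodromy is transitive. Thus $\Sigma$ is connected, and so is the compact oriented surface with boundary
\[
\Sigma_r:=\{|t|\le r^2\}\subset\Sigma\qquad\text{for }r^2>n.
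\]
The arguments $(z_1,z_2)$ of $\psi$, and the discrepancy that $\psi$ has to deal with, are given by
\[
\pi=(\pi_1,\pi_2):=\Big(\zeta(s_1),\,-\sum_{k\in I}\zeta(s_k)\Big):\ \Sigma\longrightarrow\C^2,
\qquad
D:=g(\pi_2)-t:\ \Sigma\longrightarrow\C.
\]

\begin{lemma}\label{lem:finite}
The map $\pi$ is proper, and $D$ is constant on its fibers. Only finitely many points of $\Sigma$ lie in fibers with more than one element.
\end{lemma}

\begin{proof}
The first two assertions follow from $t=g(\pi_1)+1$. Suppose that two distinct points $(t,(s_k))$ and $(t,(s'_k))$ have the same image.
Then $s'_k=-s_k$ for the indices in the nonempty set $J:=\{k:s_k'\ne s_k\}$. As $E$ is even, the equality of the values of $\pi_2$ says that $\sum_{k\in J}s_k=0$.
The regular function $\sum_{k\in J}s_k$ does not vanish identically on~$\Sigma$, as we see by changing the sign of one summand.
Since $\Sigma$ is a smooth connected algebraic curve, this function has finitely many zeros. There are finitely many sets~$J$.
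\end{proof}

\begin{lemma}\label{lem:winding}
For all sufficiently large $r$, the function $D$ has no zeros on $\partial\Sigma_r$, and the sum of its winding numbers along the components
of $\partial\Sigma_r$ is zero.
\end{lemma}

\begin{proof}
The boundary $\partial\Sigma_r$ consists of $2^{n-2}$ circles, one for each sign vector $\eps=(\eps_k)_{k\in I}$ with $\eps_1=1$.
With the boundary orientation, and with the principal branch of the square root, they are parametrized by
\[
t=s^2,\qquad s_k=\eps_ks\sqrt{1-k/s^2},\qquad s=re^{\ii\theta},\quad0\le\theta\le2\pi.
\]
Put $z_\eps(\theta):=-\sum_{k\in I}\zeta(\eps_ke^{\ii\theta})$. By homogeneity, as $r\to\infty$ the restriction of $r^{-2}D$ to the circle of $\eps$
converges uniformly to
\[
g(z_\eps(\theta))-e^{2\ii\theta}\ =\ \prod_{\eps_2=\pm1}\big(\zeta^{-1}(z_\eps(\theta))-\eps_2e^{\ii\theta}\big).
\]
Fix $\eps_2$, and let $j$ be the number of negative signs among $\eps_1,\dots,\eps_n$. The homotopy
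\[
\zeta_\lambda\big(\zeta^{-1}(z_\eps(\theta))\big)-\zeta_\lambda(\eps_2e^{\ii\theta}),\qquad0\le\lambda\le1,
\]
starts at the corresponding factor. By \eqref{eq:sum} it ends at $-ne^{\ii\theta}(w(\theta)-c_j)$, which is never zero.
As all the maps $\zeta_\lambda$ are injective, the entire homotopy avoids zero. So the factor has no zeros, and its winding number is $1+m_j$.

It remains to sum over all $(\eps_1,\dots,\eps_n)$ with $\eps_1=1$. Reversing all signs replaces $j$ by $n-j$, and $m_j=m_{n-j}$.
The total is thus $\frac12\sum_{j=0}^n\binom nj(1+m_j)$, which is zero by Lemma~\ref{lem:curve}(ii).
\end{proof}

\subsection{Removing the coincidences}

\begin{proof}[Proof of Proposition~\ref{prop:key}(b)]
Choose $r$ so large that Lemma~\ref{lem:winding} applies to all radii $\ge r$, and that the finite set $P\subset\Sigma$ of Lemma~\ref{lem:finite}
lies in the interior of~$\Sigma_r$. A map from the boundary of a compact \emph{connected} oriented surface to $\C\setminus\{0\}$ extends over the surface
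if its total winding number is zero. Hence there is a continuous map
\[
D':\Sigma\longrightarrow\C\setminus\{0\}
\]
that agrees with $D$ outside the interior of~$\Sigma_r$. We may assume that $D'=1$ on~$P$: multiply $D'$ by $e^{\varphi}$, where $\varphi$ is a continuous
complex function supported in the interior of $\Sigma_r$ with suitable values on~$P$.

Now $D'-D$ has compact support and is constant on the fibers of~$\pi$. As $\pi$ is proper, $D'-D$ descends to a bounded continuous function on the closed set
$\pi(\Sigma)\subset\C^2$. By Tietze's theorem there is a bounded continuous $\psi:\C^2\to\C$ with $\psi\circ\pi=D'-D$.

Suppose that $z_1+\dots+z_n=0$ and that $g(z_k)+k=t$ for all $k\in I$. Then $x:=(t,(\zeta^{-1}(z_k))_{k\in I})$ is a point of $\Sigma$ with $\pi(x)=(z_1,z_2)$, and
\[
g(z_2)+\psi(z_1,z_2)-t\ =\ D(x)+\big(D'(x)-D(x)\big)\ =\ D'(x)\ \ne\ 0.\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

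\section{Fewer Functions in High Dimensions}\label{sec:linear}

For Theorem~\ref{thm:linear} we let each function serve two purposes. Up to a small error it is a coordinate of the barycenter,
so if it is equalized, then the barycenters must differ in the remaining coordinates. The error is chosen so that the common values
encode the configuration formed by these remaining coordinates. Each piece can then evaluate its own component of an equivariant map.

The encoding is provided by a standard general position argument; compare Dym \& Gortler~\cite{DG}.
We write the elements of $W_n^{\oplus m}$ as $y=(y_1,\dots,y_n)$, with $y_k\in\R^m$ and $\sum_ky_k=0$.

\begin{lemma}\label{lem:encode}
If $\ell>2m(n-1)$, then there is a polynomial map $\alpha:\R^m\to\R^\ell$ such that
$S(y):=\frac1n\sum_k\alpha(y_k)$ takes different values on different $\Symm_n$-orbits in $W_n^{\oplus m}$.
\end{lemma}

\begin{proof}
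Let $v:\R^m\to\R^N$ list all monomials of degree at most~$n$, and put $V(y):=\frac1n\sum_kv(y_k)$. By Newton's identities, $V(y)$ determines the polynomial
$\prod_k(T-\langle X,y_k\rangle)$ in the variables $T,X_1,\dots,X_m$, and hence the orbit of~$y$.
Consider the triples $(y,y',\Lambda)$, where $\Lambda:\R^N\to\R^\ell$ is linear, $V(y)\ne V(y')$ and $\Lambda V(y)=\Lambda V(y')$.
They form a smooth manifold of dimension $2m(n-1)+N\ell-\ell<N\ell$. So some $\Lambda$ occurs in no such triple, and we take $\alpha:=\Lambda\circ v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $m:=\lfloor\frac{d-1}{2n-1}\rfloor\ge1$ and $\ell:=d-m$, so that $\ell>2m(n-1)$. Place the origin at the barycenter of $\mu$, let $R:=\max_{x\in K}\|x\|$, and write
\[
b(C):=\int_Cx\,d\mu(x)\ =\ (u(C),y(C))\in\R^\ell\times\R^m.
\]
For any equipartition we have $\sum_kb(C_k)=0$ and $\|b(C_k)\|\le R$.

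These vectors are uniformly separated. Indeed, by absolute continuity there is a $\delta>0$ such that every slab of width $2\delta$ has measure at most~$\frac1{2n}$.
Let $a$ be an affine function with $\|\nabla a\|=1$ that is nonnegative on $C_k$ and nonpositive on~$C_l$. Since $\mu(C_k)=\mu(C_l)$,
\[
\|b(C_k)-b(C_l)\|\ \ge\ \int_{C_k}a\,d\mu-\int_{C_l}a\,d\mu\ \ge\ \frac\delta n\ =:\ r.
\]
Scale the map of Lemma~\ref{lem:encode} so that $\|\alpha\|\le r/4$ on the ball of radius~$R$, and let
\[
Q:=\big\{y\in W_n^{\oplus m}:\ \|y_k\|\le R,\ \ \|y_k-y_l\|\ge r/2\ \text{ for all }k\ne l\big\}.
\]
This is a compact invariant subset of $F(\R^m,n)$. The latter space retracts equivariantly to a finite free $\Symm_n$-complex \cite[Sect.~3]{BZ}.
So the theorem of Avvakumov et al.\ \cite{AKS} quoted in the introduction gives an equivariant map
\[
\xi=(\xi_1,\dots,\xi_n):\ Q\ \longrightarrow_{\Symm_n}\ S(W_n^{\oplus2}),\qquad\xi_k(y)\in\R^2.
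\]
The fibers of the map $y\mapsto(y_1,S(y))$ on $Q$ are the orbits of the stabilizer of the index~$1$, and $\xi_1$ is constant on them.
By compactness and Tietze's theorem there is a continuous $\Xi:\R^m\times\R^\ell\to\R^2$ with $\xi_1(y)=\Xi(y_1,S(y))$ on~$Q$.
By equivariance, $\xi_k(y)=\Xi(y_k,S(y))$ for all~$k$. Our $\ell+2=d+2-m$ functions are the coordinates of
\[
f'(C):=u(C)+\alpha(y(C))\in\R^\ell,\qquad f''(C):=\Xi\big(y(C),f'(C)\big)\in\R^2.
\]
Suppose that an equipartition equalizes~$f'$, and let $y:=(y(C_1),\dots,y(C_n))$. The common value of $f'$ is the average of its values, which is~$S(y)$.
Moreover $\|u(C_k)-u(C_l)\|\le r/2$ for all $k,l$, and therefore $y\in Q$. It follows that $f''(C_k)=\xi_k(y)$.
These $n$ vectors have sum zero and are not all zero, so $f''$ is not equalized.
\end{proof}

\section{Equalizing Two Functions}\label{sec:two}

To prove Theorem~\ref{thm:two} we follow the plan of Akopyan et al.\ \cite{AAK} for one function: bisect $K$, partition each half into $q$ pieces, and compare the
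sets of values that can be achieved in the two halves. The separation argument of \cite{AAK} is specific to real values. We replace it by showing that,
as long as the \emph{square} of the Euler class survives, each of these sets has a distinguished connected component.

\subsection{A Borsuk--Ulam theorem for planar continua}

\begin{lemma}\label{lem:BU}
Let $L_u\subset\R^2$, $u\in S^3$, be nonempty connected sets whose graph $\{(u,a):a\in L_u\}$ is compact. Then $L_u\cap L_{-u}\ne\emptyset$ for some~$u$.
\end{lemma}

\begin{proof}
Assume not. Let $\widehat L_u$ be the union of $L_u$ and the bounded components of its complement. This compact set and its complement are both connected.
So by Alexander duality $\widehat L_u$ is acyclic in \v{C}ech cohomology with $\FF_2$ coefficients.
The graph of $u\mapsto\widehat L_u$ is compact as well: if $a\notin\widehat L_u$, then a small closed disk around $a$, together with a path from it to infinity,
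misses $L_u$, and hence misses $L_{u'}$ for all $u'$ near~$u$.

Thus $N:=\{u:L_{-u}\cap\widehat L_u\ne\emptyset\}$ is closed. For $u\in N$ the connected set $L_{-u}$ lies in a bounded component of $\R^2\setminus L_u$,
so $\max_{a\in L_{-u}}\|a\|<\max_{a\in L_u}\|a\|$. Hence $N\cap-N=\emptyset$. Choose an open set $O\supseteq N$ with $O\cap-O=\emptyset$, and let $Y:=S^3\setminus(O\cup-O)$.
For $u\in Y$ the connected set $\widehat L_{-u}$ misses $\partial\widehat L_u\subseteq L_u$ and is not contained in~$\widehat L_u$. So it is disjoint from~$\widehat L_u$.

Therefore the compact space
\[
\Gamma:=\{(u,a,b):u\in Y,\ a\in\widehat L_u,\ b\in\widehat L_{-u}\},
\]
with the involution $(u,a,b)\mapsto(-u,b,a)$, maps equivariantly to $S^1$ by $(a-b)/\|a-b\|$.
Let $\omega$ be the generator of $H^1(\R\mathrm P^3;\FF_2)$. The pullback of $\omega^2$ to $\Gamma/\pm$ is then zero.
The projection $\Gamma/\pm\to Y/\pm$ has acyclic fibers, so by the Vietoris--Begle theorem \cite[Sect.~6.9]{Spa} the class $\omega^2$ vanishes on $Y/\pm$,
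and thus on a neighborhood of it. On the open complement of $Y/\pm$ the double cover is trivial, so $\omega$ vanishes there.
Hence $\omega^3=0$ on $\R\mathrm P^3$, which is false.
\end{proof}

\subsection{Localizing the Euler class}

From now on, cohomology has coefficients in~$\FF_p$. Let $q=p^\nu$, and let $V=(\Z/p)^\nu\subset\Symm_q$ be the subgroup that acts regularly.
We put
\[
(G,d'):=\begin{cases}(\Symm_p,5)&\text{if }q=p,\\ (V,d)&\text{otherwise.}\end{cases}
\]
Let $\mathscr F\subset F(\R^{d'},q)\subseteq F(\R^d,q)$ be the finite complex of \cite[Sect.~3]{BZ}, an equivariant deformation retract of $F(\R^{d'},q)$.
Let $X:=\mathscr F/G$, and let $e\in H^{2(q-1)}(X)$ be the Euler class of the complex vector bundle
$\mathscr E:=\mathscr F\times_G(W_q\otimes\C)$ over~$X$.

\begin{lemma}\label{lem:domain}
There is an additive map $\beta$ from $H^{2(q-1)}(X)$ to an integral domain such that $\beta(e)\ne0$, and such that $ab=0$ implies $\beta(a)\beta(b)=0$.
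\end{lemma}

\begin{proof}
The classifying map induces a homomorphism $H^j(BG)\to H^j(X)$, which is bijective for $j=2(q-1)$ and injective for $j=4(q-1)$.
For $q=p$ this is a theorem of Cohen \cite[Thm.~5.2]{Coh}: for odd $p$ and odd $d'$, the map
$H^j(B\Symm_p)\to H^j(F(\R^{d'},p)/\Symm_p)$ is bijective for $j\le(d'-1)(p-1)$.
In the other case it holds because $F(\R^d,q)$ is $(d-2)$-connected and $d-1\ge2n-4=4(q-1)$.

Let $\beta$ be the inverse of this bijection, followed by the ring homomorphism
\[
H^*(BG)\ \longrightarrow\ H^*(BV)\ \longrightarrow\ H^*(BV)/\text{nilpotents}\ =\ \FF_p[t_1,\dots,t_\nu].
\]
The assertion about products follows from injectivity in degree $4(q-1)$. As a representation of~$V$, the space $W_q\otimes\C$ is the sum of all nontrivial characters.
So $\beta(e)$ is the product of all nonzero linear forms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
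Combine the two functions into a map $f$ with values in $\R^2=\C$. For $u\in S^3\subset S^{d-1}$ let $K_u$ be the half of $K$, by volume,
that is cut off by a halfspace with outer normal~$u$. For $x\in\mathscr F$ let $C_1(u,x),\dots,C_q(u,x)$ be the partition of $K_u$ into pieces of equal volume
by a power diagram with sites~$x$. It is equivariant in $x$ and continuous in $(u,x)$; see \cite[Sect.~2]{KHA} and, for joint continuity in the body and the sites, \cite{BS}.
The mean of the values $f(C_k(u,x))$ defines a map $\phi_u:X\to\R^2$, and their deviations from the mean define a section of~$\mathscr E$.
Let $Z_u\subseteq X$ be the zero set of this section, and $A_u:=\phi_u(Z_u)$. The graph of $u\mapsto A_u$ is compact.
It suffices to find a $u$ with $A_u\cap A_{-u}\ne\emptyset$.

Let $B$ be a clopen subset of~$A_u$. Then $Z_B:=Z_u\cap\phi_u^{-1}(B)$ is clopen in~$Z_u$. Pull back the Thom class of $\mathscr E$ by the section, restricted to a neighborhood of $Z_B$
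that contains no other zeros. By excision this gives a class in $H^{2(q-1)}(X,X\setminus Z_B)$. Let $e_u(B)$ be its image in $H^{2(q-1)}(X)$. We use three properties.
\begin{itemize}
\item[(1)] The assignment $B\mapsto e_u(B)$ is finitely additive, and $e_u(A_u)=e$.
\item[(2)] If $B\cap B'=\emptyset$, then $e_u(B)\,e_u(B')=0$, since this product comes from $H^*(X,X)$.
\item[(3)] If $U\subset\R^2$ is open and $\partial U\cap A_{u_0}=\emptyset$, then $e_u(U\cap A_u)$ is defined and constant for $u$ in a small closed ball $\Delta$ around~$u_0$.
Indeed, $\partial U\cap A_u=\emptyset$ for all $u\in\Delta$, and the same construction on $\Delta\times X$ yields a class that restricts to $e_u(U\cap A_u)$ on each slice.
\end{itemize}
Call $B$ \emph{heavy} if $\beta(e_u(B))\ne0$. By (1), (2) and Lemma~\ref{lem:domain}, in every finite partition of $A_u$ into clopen sets exactly one part is heavy.
So the heavy sets form an ultrafilter in the algebra of clopen subsets of the compact set~$A_u$. Their intersection $L_u$ is therefore a connected component of~$A_u$.

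The graph of $u\mapsto L_u$ is closed. To see this, let $a\notin L_{u_0}$, and choose a heavy set $B\subseteq A_{u_0}$ with $a\notin B$.
Take an open set $U\supseteq B$ whose closure misses $a$ and $A_{u_0}\setminus B$. By (3), for $u$ near $u_0$ the set $U\cap A_u$ is heavy, so $L_u\subseteq U$.

Now Lemma~\ref{lem:BU} provides a $u$ and a point $a\in L_u\cap L_{-u}$. Each of the two halves $K_u$ and $K_{-u}$ has a partition into $q$ convex pieces of equal volume
on which $f$ takes the value~$a$. Together these form the required partition of~$K$.
\end{proof}

\subsection*{What remains open}

Let $\kappa(d,n)$ be the largest number of continuous functions that can always be equalized by a partition of a convex body in $\R^d$ into $n$ convex pieces of equal volume.
For prime powers $\kappa(d,n)=d-1$, since the $d$ coordinates of the barycenter are never equalized. For the other values of $n$ our results, with the lower bound $1$ from \cite{AAK}, read as follows.

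\begin{corollary}
If $n$ is not a prime power and $d\ge3$, then
\[
1\ \le\ \kappa(d,n)\ \le\ \min\Big\{d-2,\ \ d+1-\Big\lfloor\frac{d-1}{2n-1}\Big\rfloor\Big\}.
\]
In particular $\kappa(3,n)=1$. For every odd prime $p$ and all $d\ge5$ we have $\kappa(d,2p)\ge2$.
\end{corollary}

We have not determined $\kappa(d,n)$ for $d\ge4$, and we do not know whether it stays bounded as $d\to\infty$. The first open case is whether $\kappa(4,6)$ is $1$ or~$2$.
Moreover, our counterexamples use functions built for the purpose. They do not decide whether every convex body in $\R^3$ can be cut into six convex pieces
of equal volume, surface area and mean width.

\end{document}
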